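\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tH}{\widetilde H}
\newcommand{\tf}{\tilde f}
\newcommand{\pf}{\noindent{\bf Proof.} }

\title{On the limiting mass of a star composed of relativistic electrons and nuclei}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The largest amount of neutral matter with relativistic electrons and Coulomb forces that can resist Newtonian gravity is determined to leading order as the gravitational constant tends to zero, the fine structure constant $\alpha$ being fixed. It is given by Chandrasekhar's formula, with the energy constant of the free electron gas replaced by the strictly smaller constant of the interacting plasma. Below the limit, the ground state obeys hydrostatic theory with the exact equation of state. For Brown--Ravenhall electrons the limiting mass is located to within a factor $1-O(\alpha)$.
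\end{abstract}

\section{Introduction}

The star of the title is described by the operator
\begin{equation}\label{H}
H-GW,\qquad H:=\sum_{i=1}^N t(p_i)+\alpha V,\qquad t(p):=\sqrt{p^2+m^2}-m,
\end{equation}
where
\[
V:=\sum_{a<a'}\frac{e_ae_{a'}}{|y_a-y_{a'}|},\qquad
W:=\sum_{a<a'}\frac{m_am_{a'}}{|y_a-y_{a'}|}.
\]
We take $\hbar=c=1$ and use the following conventions.
\begin{itemize}
\item There are $N$ electrons with positions $x_i$, momenta $p_i=-i\nabla_{x_i}$ and $q=2$ spin states. There are $K$ nuclei at distinct points $X=\{R_1,\dots,R_K\}$, over which the energy is also minimized.
\item The indices $a,a'$ run through all $N+K$ particles, and $y_a$ is the position of particle $a$. The pair $(e_a,m_a)$ is $(-1,m_e)$ for an electron and $(Z,M)$ for a nucleus, where $Z$ is a positive integer. We put $M_*:=M+Zm_e$.
\item $\alpha>0$ is the fine structure constant and $G$ the gravitational constant. Physically $m=m_e$, but it is convenient to keep the two apart. $H_0$ denotes $H$ with $m=0$, so that $H_0-mN\le H\le H_0$.
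\item A {\em state} consists of $X$ and a normalized antisymmetric wave function of class $H^{1/2}$, and $\av{\cdot}$ denotes expectation. A state is {\em neutral} if $N=ZK$. It {\em lies in} a ball if all its particles do so almost surely.
\end{itemize}
The ground state energy of the star is
\[
E(K,G):=\inf\{\av{H-GW}:\ \mbox{neutral states with $K$ nuclei}\}.
\]

Some history is needed to explain the problem. At high momenta the kinetic and potential energies scale alike, so stability depends on the values of constants. For one electron and one nucleus, $H$ is bounded below exactly when $Z\alpha\le2/\pi$. If the electron is instead confined to the positive spectral subspace of the free Dirac operator, as proposed by Brown and Ravenhall, the threshold is $2/(\pi/2+2/\pi)$ [6]. Burenkov and Evans [2] and Tix [19] showed that the energy, rest mass included, remains positive up to that value. For arbitrary $N$ and $K$, Lieb and Yau [17] proved that $H_0\ge0$ if $Z\alpha\le2/\pi$ and $\alpha\le1/(47q)$. Lieb, Loss and Siedentop [13] proved the same if
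\begin{equation}\label{LLS}
\tfrac{\pi}{2}Z+2.2159\,q^{1/3}Z^{2/3}+1.0307\,q^{1/3}\le1/\alpha .
\end{equation}
A corresponding theorem for the Brown--Ravenhall model is in [10]. We assume throughout that stability holds with some room to spare:
\begin{equation}\label{S}
\sum_{i=1}^N|p_i|+\alpha_1V\ge0\quad\mbox{for some $\alpha_1>\alpha$ and all $N$, $X$.}
\end{equation}
For $q=2$ and the physical value of $\alpha$, this is true for all $Z\le87$.

Under (\ref{S}) only gravity can cause collapse, and Chandrasekhar [3] predicted when it does. Lieb and Thirring [15] and Lieb and Yau [16] derived the collapse from quantum mechanics for a single species of {\em uncharged} fermions, and [16] obtains the exact asymptotic constant. To apply this to a white dwarf one has to suppose that the Coulomb forces do nothing except tie the nuclei, which carry the mass, to the electrons, which supply the pressure. The inclusion of these forces is discussed in [14, Chapter 13], but to our knowledge no asymptotically exact result has been proved for (\ref{H}). They are not a vanishing perturbation, since they have the same homogeneity as the kinetic energy. Indeed, Salpeter's approximate calculation [18] indicates that they alter the pressure by a fixed fraction at all high densities.

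We determine the limiting mass for (\ref{H}) with no expansion in $\alpha$, together with the energy and density below the limit. The tools are the ball packings of Lieb and Lebowitz [12], the sliding localization of Conlon, Lieb and Yau [4] (see also [8, 9]), and an average over widely separated scales in the spirit of Fefferman [7]. Local density approximations for other Coulomb problems are proved by related means in [11]. The particular difficulties here are that a collapsing star has no fixed length scale, and that its parts need not be neutral.

\section{The main results}

Let $B_\ell$ be the open ball of radius $\ell$ about the origin. For a ball $B$, let $e(B,k)$ be the infimum of $\av H$ over neutral states with $k$ nuclei lying in $B$. Gravity plays no part in this definition. Put $b_0:=\frac34(3\pi^2)^{1/3}Z^{4/3}$, the energy constant of the free electron gas.

\begin{theorem}\label{T1}
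Assume (\ref{S}). For every $n\ge0$ the limit
\begin{equation}\label{f}
f(n):=\lim_{\ell\to\infty,\ k/|B_\ell|\to n}\frac{e(B_\ell,k)}{|B_\ell|}
\end{equation}
exists, and $f$ is convex. If $m=0$ then $f(n)=bn^{4/3}$ with a constant $b=b(\alpha,Z)>0$. For all $m\ge0$,
\begin{equation}\label{fb}
bn^{4/3}-Zmn\le f(n)\le bn^{4/3}.
\end{equation}
Moreover,
\begin{equation}\label{b}
(1-\alpha/\alpha_1)\,b_0\le b\le b_0-\alpha Z^2/9 .
\end{equation}
\end{theorem}

Let $\mathcal P$ be the set of probability densities in $L^{4/3}(\R^3)$, and define
\[
D(\rho):=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy,\qquad
\sigma:=\sup_{\rho\in\mathcal P}\frac{D(\rho)}{\int\rho^{4/3}},
\]
\[
F(\tau):=\inf_{\rho\in\mathcal P}\Big\{\int f(\rho)-\tau D(\rho)\Big\}.
\]
The constant $\sigma$ is finite by the Hardy--Littlewood--Sobolev inequality, and is approximately $1.092$ (see [16]). By (\ref{fb}), $-Zm\le F(\tau)\le0$ for $0\le\tau\le b/\sigma$. The central result is

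\begin{theorem}\label{T2}
Assume (\ref{S}) and $m>0$. Let $K\to\infty$ and $G\to0$ in such a way that $GM_*^2K^{2/3}\to\tau\in(0,\infty)$.
\begin{enumerate}
\item If $\tau<b/\sigma$, then $E(K,G)/K\to F(\tau)$.
\item If $\tau>b/\sigma$, then $E(K,G)=-\infty$ for all large $K$.
\item Let $\tau<b/\sigma$, and take neutral states with $\av{H-GW}/K\to F(\tau)$. Their nuclei can be smeared over balls of radius $o(K^{1/3})$ in such a way that the resulting densities $\rho_K$ give a minimizing sequence $x\mapsto\rho_K(K^{1/3}x)$ for $F(\tau)$.
\end{enumerate}
\end{theorem}

Let $K_c(G)$ be the supremum of those $K$ for which $E(K,G)>-\infty$. Chandrasekhar's value for this number is
\[
K_{Ch}(G):=\Big(\frac{b_0}{\sigma GM_*^2}\Big)^{3/2}.
\]

\begin{theorem}\label{T3}
Assume (\ref{S}) and $m>0$. Then
\[
\lim_{G\to0}\frac{K_c(G)}{K_{Ch}(G)}=\Big(\frac b{b_0}\Big)^{3/2}<1 .
\]
\end{theorem}
\pf For $\tau<b/\sigma$, part 1 of Theorem \ref{T2} shows that $K=\lfloor(\tau/GM_*^2)^{3/2}\rfloor$ gives a finite energy when $G$ is small. Now let $\tau>b/\sigma$, and suppose that $E(K,G)$ is finite along a sequence with $G\to0$ and $GM_*^2K^{2/3}\ge\tau$. As $W\ge0$, it stays finite when $G$ is lowered until equality holds. This contradicts part 2. The strict inequality comes from (\ref{b}).

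\begin{remark}\rm
The Coulomb forces thus reduce the limiting mass $M_*K_c$ by a definite factor, which tends to $1$ as $\alpha\to0$ with $Z$ fixed. For carbon, (\ref{LLS}) and (\ref{b}) place the factor between $0.78$ and $1$.

Hypothesis (\ref{S}) excludes only one borderline value of $\alpha$. For if $H_0\ge0$ fails, a dilation shows that large neutral systems have energy $-\infty$ even without gravity.
\end{remark}

In the Brown--Ravenhall model the form (\ref{H}) is taken with $q=4$, and every electron is confined to the range of the positive spectral projection $\Lambda_+$ of $\boldsymbol\alpha\cdot p+m\beta$. For $N=K=1$ and $G=0$ this gives the operator of [2], less its rest mass. Let $K_c^B(G)$ be the corresponding critical number.

\begin{theorem}\label{T4}
Let $m>0$ and let (\ref{S}) hold with $q=4$. Then
\[
(1-\alpha/\alpha_1)^{3/2}\le\liminf_{G\to0}\frac{K^B_c(G)}{K_{Ch}(G)}
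\le\limsup_{G\to0}\frac{K^B_c(G)}{K_{Ch}(G)}\le1 .
\]
\end{theorem}

\begin{remark}\rm
By (\ref{LLS}), Theorem \ref{T4} applies at the physical $\alpha$ for $Z\le54$. It falls short of Theorem \ref{T3}, as we do not prove that the limit exists in this model. We also do not treat $\tau=b/\sigma$, or nuclei with kinetic energy.
\end{remark}

\section{Proof of Theorem \ref{T1}}

In Sections 3 and 4 we allow $m\ge0$. The letters $c,C$ denote positive constants which may depend on the fixed parameters of the model, but not on the state, $N$, $K$ or $G$.

For use in Section 5 we note the following. Apart from the proof of (\ref{b}), the arguments for $m=0$ apply whenever (\ref{S}) holds and $t$ has these properties:
\begin{equation}\label{class}
\begin{minipage}{0.84\textwidth}
$t(p)$ is a Hermitian $q\times q$ matrix, Lipschitz and homogeneous of degree one in $p$, with $|p|\le t(p)\le C|p|$, and invariant under rotations acting on space and spin together.
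\end{minipage}
\end{equation}

Given a state, let $\varrho$ be its electron density, and put
\[
T:=\Big\langle\sum_i|p_i|\Big\rangle,\quad d(x):=\mathrm{dist}(x,X),\quad
\delta_j:=\min_{k\ne j}|R_j-R_k|,\quad S:=\sum_j\delta_j^{-1},
\]
with $S=0$ if $K\le1$. Besides Kato's inequality $|x|^{-1}\le\frac\pi2|p|$, we quote three inequalities:
\begin{gather}
V\ge-(2Z+1)\sum_id(x_i)^{-1}+\tfrac14Z^2S,\label{Bax}\\
\int\varrho^{4/3}\le CT,\qquad
\Big\langle\sum_i\big(\min_{k\ne i}|x_i-x_k|\big)^{-1}\Big\rangle\le CT.\label{DLY}
\end{gather}
The first is Baxter's [1], in the form given in [14, Theorem 5.4]. The second is due to Daubechies [5], and the third is [17, Theorem 5].

\begin{lemma}\label{L1}
Every state satisfies
\begin{equation}\label{coer}
\av{H_0}\ge c\,(T+S)
\end{equation}
and, whenever $\nu\ge0$ and the real numbers $z_a$ satisfy $|z_a|\le1$,
\begin{equation}\label{Ons}
\Big\langle\sum_{a<a'}z_az_{a'}\frac{e^{-\nu|y_a-y_{a'}|}}{|y_a-y_{a'}|}\Big\rangle\ge-C(T+S).
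\end{equation}
If the state lies in a ball $B$, then
\begin{equation}\label{bath}
T\ge\tfrac34(6\pi^2/q)^{1/3}N^{4/3}|B|^{-1/3}.
\end{equation}
\end{lemma}
\pf We first show that
\begin{equation}\label{near}
\int\varrho/d\le C(T+T^{3/4}S^{1/4}).
\end{equation}
For $K=1$ this is Kato's inequality, so let $K\ge2$. The balls $O_j$ with centre $R_j$ and radius $\delta_j/2$ are disjoint. Kato's inequality, a bounded extension operator for $H^{1/2}$ of the unit ball, and scaling give
\[
\int_{O_j}\frac{\varrho}{d}\le C\iint_{O_j\times O_j}\frac{|\sqrt{\varrho(x)}-\sqrt{\varrho(y)}|^2}{|x-y|^4}\,dx\,dy+\frac C{\delta_j}\int_{O_j}\varrho .
\]
The double integrals add up to at most $CT$. This follows from the same double integral representation of $|p|$ and the triangle inequality in the remaining variables. Let $w=1/\delta_j$ on $O_j$ and $w=1/d$ elsewhere. Then
\[
\int w^4\le CS+\sum_j\int_{\R^3\setminus O_j}|x-R_j|^{-4}dx\le CS .
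\]
Hence $\int\varrho w\le CT^{3/4}S^{1/4}$ by H\"older's inequality and (\ref{DLY}), and (\ref{near}) follows.

By (\ref{Bax}) and (\ref{near}), $T+\alpha_2\av V\ge\frac12T+\frac18\alpha_2Z^2S$ for some small $\alpha_2\in(0,\alpha)$. A convex combination of this with (\ref{S}) gives (\ref{coer}).

For (\ref{Ons}) we use Onsager's argument. Let $2s_a$ be the distance from particle $a$ to the nearest other particle. Spread the charge $z_a\nu s_a/\sinh(\nu s_a)$, read as $z_a$ if $\nu=0$, uniformly over the sphere of radius $s_a$ about $y_a$. The mutual energies are unchanged and each self-energy is at most $1/(2s_a)$. As the kernel is positive definite, the sum in (\ref{Ons}) is at least $-\sum_a1/(2s_a)$.

The electrons contribute at most $C(T+S)$ to the expectation of $\sum_a1/(2s_a)$, by (\ref{DLY}) and (\ref{near}). The nuclei contribute at most $2S+\int\varrho/d$, since each electron belongs to at most one $O_j$. This proves (\ref{Ons}).

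Finally, for a state lying in $B$, Bessel's inequality bounds the momentum density of each spin component by $(2\pi)^{-3}|B|$. Filling the lowest momenta gives (\ref{bath}).

\begin{lemma}\label{L2}
Let neutral states with $k_i$ nuclei and energies $\av H_i$ lie in finitely many disjoint balls with centres $c_i$. Then there is a neutral state in the union of the balls, with $\sum k_i$ nuclei, for which
\[
\av{H-GW}\le\sum_i\av H_i-GM_*^2\sum_{i<j}\frac{k_ik_j}{|c_i-c_j|}.
\]
\end{lemma}
\pf Take the antisymmetrized product. Since the supports are disjoint, the one-particle density matrices add, and hence so do the kinetic energies. Electrons in different balls are independent. Rotate the states independently and uniformly about the $c_i$. By Newton's theorem, the mean Coulomb interaction between two balls is zero, and their mean gravitational interaction is as stated. The gravitational energy within a ball is negative. Some choice of the rotations does at least as well as the mean.

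\medskip
For the moment let $f(n)$ denote the {\em lower} limit in (\ref{f}). Then $f(n)\ge-Zmn$. A single neutral atom in a ball of radius $r$ costs at most $C/r$, so Lemma \ref{L2} shows that $f(n)<\infty$ and $f(0)=0$. By a {\em step function} we mean a finite sum $\rho=\sum n_s1_{\Omega_s}$, where $n_s\ge0$ and the $\Omega_s$ are disjoint bounded open sets with boundaries of measure zero.

\begin{lemma}\label{L3}
Let $\rho$ be a step function, and let $L\to\infty$ and $K/L^3\to\int\rho$. There are disjoint balls $B^i\subset L\bigcup\Omega_s$, with centres $c_i$, and integers $k_i\ge0$ with sum $K$, such that $\max k_i=o(L^3)$,
\[
\limsup L^{-3}\sum_ie(B^i,k_i)\le\int f(\rho),\qquad
L^{-3}\sum_ik_i\delta_{c_i/L}\rightharpoonup\rho .
\]
\end{lemma}
\pf It suffices to treat $\rho=n1_\Omega$. If $n=0$ we put single atoms into unit balls. So let $0<\ep<\min(n,1)$. There are arbitrarily large radii $r$, with associated integers $k$, such that
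\[
\big|\,k/|B_r|-n\big|<\ep^2,\qquad e(B_r,k)<(f(n)+\ep)|B_r| .
\]
Choose an open set $\Omega'\subset\Omega$ with null boundary and $|\Omega'|=(1-\ep)|\Omega|$.

Following [12], place a ball of radius $r_1$ in each cube of a grid of mesh $2r_1$ that lies in $L\Omega'$. Treat the uncovered set in the same way with a radius $r_2$, and so on. Each stage covers the fraction $\pi/6$ of what remains, apart from boundary layers. These have small relative volume when $r_1/L$ and the ratios $r_{j+1}/r_j$ are small. Hence finitely many of the above radii, chosen independently of $L$, leave a fraction less than $\ep^2$ of $L\Omega'$ uncovered for all large $L$.

For large $L$ these balls hold fewer than $K$ nuclei, because $(1-\ep)(n+\ep^2)<n$. The deficit is at most $C\ep L^3$, where $C$ now depends also on $n$ and $\Omega$. We make it up with single atoms in $L(\Omega\setminus\overline{\Omega'})$, using balls of a radius independent of $\ep$ and $L$.

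The total energy is at most $(f(n)|\Omega|+C\ep)L^3$. The function $\sum k_i|B^i|^{-1}1_{B^i}$ differs from $n1_{L\Omega}$ by at most $C\ep L^3$ in $L^1$. Letting $\ep\to0$ sufficiently slowly as $L\to\infty$ proves the lemma.

\medskip
\noindent{\bf Proof of Theorem \ref{T1}.}
Apply Lemmas \ref{L2} and \ref{L3} with $G=0$ and $\rho=n1_{B_1}$. This shows that the limit (\ref{f}) exists. A step function taking two values in $B_1$ shows that $f$ is convex. For $m=0$ we have $e(B_\ell,k)=e(B_1,k)/\ell$, so $f(n)=bn^{4/3}$, and $b>0$ by (\ref{coer}) and (\ref{bath}). The bounds $H_0-mN\le H\le H_0$ give (\ref{fb}).

By (\ref{S}), $\av{H_0}\ge(1-\alpha/\alpha_1)T$. With (\ref{bath}) this gives the lower bound in (\ref{b}).

For the upper bound let $|B|=k\to\infty$, and take the Slater determinant of the lowest $Zk$ Dirichlet orbitals of $B$. By Jensen's inequality and Weyl's law, $T\le(b_0+o(1))k$. Write its density as $\varrho=\sum_{j=1}^k\varrho_j$ with $\varrho_j\ge0$ and $\int\varrho_j=Z$. Place the nuclei independently with distributions $\varrho_j/Z$. The electron repulsion in a determinant is at most $D(\varrho)$, so the mean of $\av V$ is at most
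\[
D(\varrho)-2D(\varrho)+\Big(D(\varrho)-\sum_jD(\varrho_j)\Big)=-\sum_jD(\varrho_j).
\]
Cover $B$ by $(\frac12+o(1))k$ grid cubes of volume $2$. From each cube take as many pieces $\varrho_j$ as possible, leaving a mass less than $Z$. Then at least $(\frac12-o(1))k$ of the pieces are supported in a single cube, and for these $D(\varrho_j)\ge Z^2/(2\cdot2^{1/3}\sqrt3)$. Since $4\cdot2^{1/3}\sqrt3<9$, the upper bound in (\ref{b}) follows.

\section{Proof of Theorem \ref{T2}}

Write $\kappa:=GM_*^2$. The upper bounds follow quickly from Section 3.

\begin{lemma}\label{L4}
If $K\to\infty$ and $\kappa K^{2/3}\to\tau$, then $\limsup E(K,G)/K\le F(\tau)$. If $\tau>b/\sigma$, then $E(K,G)=-\infty$ for large $K$.
\end{lemma}
\pf Let $\rho\in\mathcal P$ be a step function, and use Lemma \ref{L3} with $L=K^{1/3}$. Truncate the kernel $|x|^{-1}$ at a large height. Weak convergence and $\max k_i=o(K)$ then give
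\[
\liminf K^{-5/3}\sum_{i<j}\frac{k_ik_j}{|c_i-c_j|}\ge D(\rho).
\]
By Lemma \ref{L2}, $\limsup E(K,G)/K\le\int f(\rho)-\tau D(\rho)$. The right side is continuous in $L^1\cap L^{4/3}$, where step functions are dense. This proves the first assertion.

If $\tau>b/\sigma$, the same argument with $m=0$ gives states with $\av{H_0-GW}<0$. Shrinking such a state sends this quantity to $-\infty$, and $H\le H_0$.

\medskip
For the lower bound we shall cut the star into pieces. These need not be neutral, and very dilute pieces must be estimated without an error proportional to their volume. The next two lemmas deal with these points.

\begin{lemma}\label{L5}
There are constants $e_0\in[-Zm,0]$ and $\mu_e\in\R$, both zero if $m=0$, such that
\[
\tH:=H-e_0K-\mu_e(N-ZK)\ge0
\]
for all $N$ and $X$. The convex function $\tf(n):=f(n)-e_0n$ is non-negative, and $\tf(n)/n\to0$ as $n\to0$.
\end{lemma}
\pf The case $m=0$ is clear. Let $E_{N,K}\in[-mN,0]$ be the infimum of $\av H$ over all states with $N$ electrons and $K$ nuclei. It is subadditive in $(N,K)$, since systems can be placed far apart. Put
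\[
e_0:=\inf_{K\ge1}E_{ZK,K}/K,\qquad g:=E_{N,K}-e_0K,\qquad P:=N-ZK .
\]
Then $g\ge0$ if $P=0$. If two systems have $P>0>P'$, then $|P'|$ copies of the first and $P$ copies of the second form a neutral system. Hence $|P'|g+Pg'\ge0$, that is, $g'/P'\le g/P$. Any $\mu_e$ between the supremum of the left side and the infimum of the right side has the required property. It follows that $\tf\ge0$.

Given $\ep>0$, there is a neutral state lying in some ball with $\av\tH\le\ep K$. Repeat it on a cubic lattice and use Lemma \ref{L2}. This gives $\tf(n_1)\le\ep n_1$ for some $n_1>0$. By convexity, $\tf(n)\le\ep n$ for all $n\le n_1$.

\begin{lemma}\label{L6}
For every $\mu\in\R$,
\[
\liminf_{\ell\to\infty}|B_\ell|^{-1}\inf\big(\av\tH-\mu K\big)\ge\inf_{n\ge0}\big(\tf(n)-\mu n\big),
\]
where the infimum on the left is over all states lying in $B_\ell$, neutral or not.
\end{lemma}
\pf Constants here may depend on $\mu$. For neutral states, (\ref{coer}) and (\ref{bath}) give $\av\tH-\mu K\ge cK^{4/3}/\ell-CK$. So only bounded densities matter, and the assertion follows from (\ref{f}). It is therefore enough to turn an arbitrary state in $B_\ell$, $\ell\ge1$, into a neutral state in $B_{\ell+4}$ while raising $\av\tH-\mu K$ by at most $C\ell$.

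Let $Q=ZK-N\ne0$, and let $e\in\{-1,Z\}$ have the sign opposite to $Q$. Put
\[
j:=\lceil|Q/e|\rceil,\qquad \ell':=\ell+1,\qquad s:=\min(1,\ell'/\sqrt j).
\]
Choose points $w_1,\dots,w_j$ successively on the sphere of radius $\ell'$, at mutual distances at least $s$. Each point excludes the fraction $s^2/(4\ell'^2)$ of the sphere, so three quarters of it always remain available. By Newton's theorem we may thus arrange that
\[
\sum_{i'<i}|w_i-w_{i'}|^{-1}\le\frac{4(i-1)}{3\ell'}\qquad(1\le i\le j).
\]
At each $w_i$ put a particle of charge $e$. This is either a nucleus, or an electron in a radial orbital of radius $s/2$ with kinetic energy at most $C/s$.

Average over rotations of the original state. Since $|Q|\ge|e|(j-1)$, the mean change of $\av V$ is at most
\[
\frac1{\ell'}\Big(-|Qe|j+\frac23e^2j(j-1)\Big)\le-\frac{j(j-1)}{3\ell'}.
\]
For some rotation, $\av\tH-\mu K$ therefore increases by at most
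\[
Cj\Big(1+\frac{\sqrt j}{\ell'}\Big)-\frac{\alpha j(j-1)}{3\ell'}\le C\ell ,
\]
uniformly in $j$. The new state lies in $B_{\ell+2}$. It is neutral if electrons were added. If nuclei were added, its charge lies in $[0,Z)$, and at most one repetition of the step makes it neutral.

\medskip
A {\em mixture} is a probability average of states, in which $N$ and $X$ may vary.

\begin{lemma}\label{L7}
For every $\ep\in(0,1)$ there is an $A$ with the following property. Let $r>0$, with $r\ge A$ if $m>0$. Any mixture lying in $B_r$ with $\av K=n|B_r|$ satisfies
\[
\av\tH\ge|B_r|\big((1-\ep)\tf(n)-\ep mn-An/r\big).
\]
\end{lemma}
\pf Let $\phi_r(n)$ be the infimum of $\av\tH/|B_r|$ over such mixtures. It is convex, non-negative and zero at $n=0$, hence non-decreasing. For $n>0$, apply Lemma \ref{L6} with $\mu$ a subgradient of $\tf$ at $n$. This gives $\phi_r(n)\ge\tf(n)-o(1)$ as $r\to\infty$. By monotonicity and the continuity of $\tf$, the estimate is uniform on compact subsets of $(0,\infty)$.

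If $m=0$, scaling gives $\phi_r(n)=n^{4/3}\phi_{rn^{1/3}}(1)$. This is at least $(1-\ep)bn^{4/3}$ once $rn^{1/3}$ exceeds some $L_\ep$. Otherwise $bn^{4/3}\le bL_\ep n/r$, and the assertion is trivial.

Let $m>0$ and $r\ge1$. We have $\tH\ge H_0-C(N+K)$. By (\ref{bath}) and (\ref{coer}),
\[
C\av N\le\tfrac14\ep\av{H_0}+C_\ep|B_r| .
\]
The massless case therefore gives $\phi_r(n)\ge(1-\ep/4)^2bn^{4/3}-Cn-C_\ep$ for large $n$. By (\ref{fb}), this exceeds $(1-\ep)\tf(n)$ for all $n$ above some $n_2$. By Lemma \ref{L5}, $\tf(n)\le\ep mn$ for all $n$ below some $n_1>0$. On $[n_1,n_2]$ we have $\phi_r\ge\tf-\ep mn_1$ for large $r$. The three ranges together prove the lemma.

\medskip
The next lemma allows the Coulomb interaction to be cut off smoothly, provided that we average over many scales.

\begin{lemma}\label{L8}
Let $h\in C_0^\infty(\R^3)$ be real and radial, with $h(0)=1-\eta$ and $0<\eta<1$. There is a $J>0$ such that, for every $\ell>0$, the function
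\[
v(x):=\frac{1-\bar h(x)-\eta e^{-|x|/\ell}}{|x|},\qquad
\bar h(x):=\frac1J\int_\ell^{\ell e^J}h(x/r)\,\frac{dr}r,
\]
is continuous and positive definite, with $v(0)=\eta/\ell$.
\end{lemma}
\pf Continuity and the value at $0$ follow from $\nabla h(0)=0$. Regard $h$ as a function of $s=|x|$. The Fourier transform of $h(x/r)/|x|$ is $4\pi k^{-2}u(rk)$, where $k$ is the modulus of the dual variable and
\[
u(k)=k\int_0^\infty h(s)\sin ks\,ds .
\]
We have $u(k)=O(k^2)$ as $k\to0$. Integration by parts gives $u(k)=h(0)+O(k^{-2})$ as $k\to\infty$. Hence $u(k)\le1-\eta+C_hk^2(1+k^2)^{-2}$, and
\[
\frac1J\int_\ell^{\ell e^J}u(rk)\,\frac{dr}r\le1-\eta+\frac{C_h}{2J(1+\ell^2k^2)}.
\]
The Fourier transform of $e^{-|x|/\ell}/|x|$ is $4\pi\ell^2/(1+\ell^2k^2)$. Consequently
\[
\hat v(k)\ge\frac{4\pi}{k^2}\cdot\frac{\eta-C_h/(2J)}{1+\ell^2k^2},
\]
which is non-negative for $J\ge C_h/(2\eta)$.

\medskip
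For a radial probability density $\omega$ supported in $B_1$, we write
\begin{equation}\label{rho}
\rho_r(x):=\sum_{j=1}^Kr^{-3}\omega\big((x-R_j)/r\big).
\end{equation}

\begin{lemma}\label{L9}
For every $\ep\in(0,1)$ there are $A\ge1$ and $\omega$ with the following property. Let $\ell>0$, with $\ell\ge A$ if $m>0$. For each neutral state there is an $r\in[\ell,A\ell]$ such that
\[
\av\tH\ge(1-\ep)\int\tf(\rho_r)-\ep mK-AK/\ell .
\]
\end{lemma}
\pf It suffices to prove this for small $\ep$, with $C\ep$ in place of $\ep$. Choose a radial $\chi\in C_0^\infty(B_1)$ with $0\le\chi\le1$, equal to $1$ on a set of measure at least $(1-\ep)|B_1|$. Put
\[
I:=\int\chi^2,\qquad\omega:=\chi^2/I,\qquad h:=\chi^2*\chi^2/I,\qquad\vartheta:=I/|B_1| .
\]
Then $1-\ep\le\vartheta\le1$, and $h(0)=1-\eta$ with $0<\eta\le\ep$.

For $z\in\R^3$ and $r>0$, let $\chi_{z,r}(x)=\chi((x-z)/r)$. We define a mixture $\av\cdot_{z,r}$ lying in the ball of radius $r$ about $z$.
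\begin{itemize}
\item Each nucleus is kept, independently, with probability $\chi_{z,r}(R_j)^2$.
\item The electrons are localized independently of the nuclei, by the usual Fock space construction (see [9]). The $k$-electron component is $\binom Nk$ times the partial trace, over the last $N-k$ variables, of the wave function multiplied by $\chi_{z,r}$ in each of the first $k$ variables and by $(1-\chi_{z,r}^2)^{1/2}$ in each of the others.
\end{itemize}
The one-particle density matrix $\gamma$ becomes $\chi_{z,r}\gamma\chi_{z,r}$, and each pair interaction acquires the factor $\chi_{z,r}(y_a)^2\chi_{z,r}(y_{a'})^2$. Also $\av K_{z,r}=\vartheta\rho_r(z)|B_r|$.

Integrate with respect to $dz/(Ir^3)$. The particle numbers are reproduced exactly. The pair interactions acquire the factor $h((y_a-y_{a'})/r)$. The symbol $t$ is replaced by its convolution with a probability density having first absolute moment $C_\ep/r$. As $t$ is Lipschitz, this is at most $t+C_\ep/r$.

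Now average over $r$ as in Lemma \ref{L8}, and denote the average by a bar. We obtain
\[
\overline{\int\av\tH_{z,r}\frac{dz}{Ir^3}}\le\av\tH+\frac{C_\ep K}\ell
-\alpha\Big\langle\sum_{a<a'}e_ae_{a'}\frac{1-\bar h(y_a-y_{a'})}{|y_a-y_{a'}|}\Big\rangle .
\]
The last kernel is $v(x)+\eta e^{-|x|/\ell}/|x|$. By Lemma \ref{L8} and (\ref{Ons}), the last expectation is at least $-CK/\ell-C\ep(T+S)$. For neutral states $\tH\ge H\ge H_0-ZmK$, so (\ref{coer}) gives $T+S\le C(\av\tH+mK)$. Thus
\begin{equation}\label{up}
\overline{\int\av\tH_{z,r}\frac{dz}{Ir^3}}\le(1+C\ep)\av\tH+C\ep mK+C_\ep K/\ell .
\end{equation}

On the other hand, Lemma \ref{L7} gives
\begin{equation}\label{low}
\int\av\tH_{z,r}\frac{dz}{Ir^3}\ge(1-\ep)\int\tf(\vartheta\rho_r)-\ep mK-C_\ep K/\ell .
\end{equation}
By (\ref{fb}), $\tf(2n)\le C(\tf(n)+mn)$. Convexity therefore yields
\[
\tf(\vartheta n)\ge\tf(n)-\ep\big(\tf(2n)-\tf(n)\big)\ge(1-C\ep)\tf(n)-C\ep mn .
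\]
Combine this with (\ref{up}) and (\ref{low}), and choose $r\in[\ell,\ell e^J]$ for which $\int\tf(\rho_r)$ does not exceed its average. The lemma follows.

\medskip
It remains to express the gravitational energy through the same density.

\begin{lemma}\label{L10}
For every state with $K\ge2$, every $r>0$ and $\ep\in(0,1)$, and $\rho_r$ as in (\ref{rho}),
\[
\av W\le(1+\ep)M_*^2D(\rho_r)+Cr^{1/2}S^{3/2}+C_\ep\av{H_0}.
\]
\end{lemma}
\pf Write $m_a=\xi_a+\zeta_a$, where $\zeta_a=-m_ee_a$. Then $\xi_a$ equals $M_*$ for a nucleus and $0$ for an electron. With $z_a=\ep^{1/2}\xi_a-\ep^{-1/2}\zeta_a$ we have the identity
\[
m_am_{a'}=(1+\ep)\xi_a\xi_{a'}+(1+\ep^{-1})\zeta_a\zeta_{a'}-z_az_{a'}.
\]
Use $\alpha\av V\le\av{H_0}$ for the second term. For the third, use (\ref{Ons}) with $\nu=0$, followed by (\ref{coer}). This gives
\[
\av W\le(1+\ep)M_*^2\sum_{j<k}|R_j-R_k|^{-1}+C_\ep\av{H_0}.
\]

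By Newton's theorem, the pairs with $|R_j-R_k|\ge2r$ contribute at most $D(\rho_r)$ to the sum. For the other pairs, let $\rho_*=\sum|O_j|^{-1}1_{O_j}$, with the disjoint balls $O_j$ of Lemma \ref{L1}. Then $\int\rho_*^{4/3}=CS$. If $x\in O_j$ and $y\in O_k$, then $|x-y|\le2|R_j-R_k|$. By Newton's theorem and Young's inequality, these pairs contribute at most
\[
\iint_{|x-y|<4r}\frac{\rho_*(x)\rho_*(y)}{|x-y|}\,dx\,dy
\le\|\rho_*\|_{4/3}^2\,\big\||x|^{-1}1_{B_{4r}}\big\|_2=Cr^{1/2}S^{3/2}.
\]

\medskip
We now choose the length $\ell$ according to the configuration of the nuclei. This gives an estimate that holds at every stage of a collapse.

\begin{lemma}\label{L11}
If $K\to\infty$ and $\kappa K^{2/3}\to\tau<b/\sigma$, there is a $\theta<1$ such that, for large $K$, all neutral states satisfy $G\av W\le\theta\av{H_0}$.
\end{lemma}
\pf Apply Lemma \ref{L9} with $m=0$ and $\ell=AK/(\ep S)$. Then $r\le C_\ep K/S$, and by (\ref{coer})
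\[
(1-\ep)\,b\int\rho_r^{4/3}\le\av{H_0}+\ep S\le(1+C\ep)\av{H_0}.
\]
Since $\int\rho_r=K$, we have $D(\rho_r)\le\sigma K^{2/3}\int\rho_r^{4/3}$. Also
\[
r^{1/2}S^{3/2}\le C_\ep K^{1/2}S\le C_\ep K^{1/2}\av{H_0}.
\]
Lemma \ref{L10} now gives
\[
G\av W\le\Big(\frac{(1+\ep)(1+C\ep)}{1-\ep}\,\frac{\sigma\kappa K^{2/3}}b+C_\ep GK^{1/2}\Big)\av{H_0}.
\]
Here $GK^{1/2}=O(K^{-1/6})$, and the lemma follows on fixing a small $\ep$.

\medskip
\noindent{\bf Proof of Theorem \ref{T2}.}
Part 2 and the upper bound in part 1 are Lemma \ref{L4}. Let $\tau<b/\sigma$, and allow the constants to depend on $\tau$. As $F(\tau)\le0$, we need only consider neutral states with $\av{H-GW}\le K$. By Lemma \ref{L11},
\[
(1-\theta)\av{H_0}\le\av{H-GW}+ZmK .
\]
Hence $\av{H_0}$, $\av\tH$ and $S$ are all at most $CK$.

Fix a small $\ep$ and apply Lemma \ref{L9} with $\ell=A/\ep$. It gives $r\le C_\ep$ and $\int\tf(\rho_r)\le CK$. Therefore
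\[
\av H=\av\tH+e_0K\ge\int f(\rho_r)-C\ep K .
\]
By (\ref{fb}) we also have $\int\rho_r^{4/3}\le CK$, and so $D(\rho_r)\le CK^{5/3}$. Lemma \ref{L10} then gives
\[
G\av W\le\tau K^{-2/3}D(\rho_r)+C\ep K+o(K),
\]
because $GS^{3/2}=O(K^{5/6})$. The function $\rho(x):=\rho_r(K^{1/3}x)$ belongs to $\mathcal P$, and we conclude that
\[
\frac{\av{H-GW}}K\ge\int f(\rho)-\tau D(\rho)-C\ep-o(1)\ge F(\tau)-C\ep-o(1).
\]
As $\ep$ is arbitrary, part 1 follows. Part 3 follows from the first of these two inequalities, on letting $\ep\to0$ so slowly that $r=o(K^{1/3})$ and the error term still tends to zero.

\section{Proof of Theorem \ref{T4}}

Let $K\to\infty$ and $\kappa K^{2/3}\to\tau$. As in the proof of Theorem \ref{T3}, it is enough to show that for large $K$ the energy is finite if $\tau<(1-\alpha/\alpha_1)b_0/\sigma$, and is $-\infty$ if $\tau>b_0/\sigma$.

For the first assertion we replace the constraint by a penalty. For $\lambda>1$ let
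\[
t^\lambda(p):=|p|+\tfrac12(\lambda-1)\big(|p|-\boldsymbol\alpha\cdot p\big).
\]
This symbol satisfies (\ref{class}) with $q=4$, and has the double eigenvalues $|p|$ and $\lambda|p|$. Let $H_0^\lambda$ and $b^\lambda$ be the corresponding Hamiltonian and constant. By (\ref{S}),
\[
H_0^\lambda\ge(1-\alpha/\alpha_1)\sum_i t^\lambda(p_i).
\]
Filling the lowest levels, as for (\ref{bath}), gives
\[
b^\lambda\ge(1-\alpha/\alpha_1)(1+\lambda^{-3})^{-1/3}b_0 .
\]
Fix $\lambda$ so large that $\tau<b^\lambda/\sigma$. By Lemma \ref{L11}, $H_0^\lambda-GW\ge0$ on neutral states for large $K$.

Now $\Lambda_+(\boldsymbol\alpha\cdot p)\Lambda_+=p^2(p^2+m^2)^{-1/2}\Lambda_+\ge(|p|-m)\Lambda_+$, so that
\[
\Lambda_+t^\lambda\Lambda_+\le\big(t+(\lambda+1)m\big)\Lambda_+ .
\]
The Brown--Ravenhall energy is therefore at least $-(\lambda+1)mZK$.

Now let $\tau>b_0/\sigma$. Choose $\rho\in\mathcal P$, constant on each of finitely many cubes and zero elsewhere, with $b_0\int\rho^{4/3}<\tau D(\rho)$. Distribute $N=ZK$ electrons among the cubes in proportion to $\rho$, in the lowest Dirichlet orbitals $u_i\in L^2(\R^3;\mathbb C^2)$. These are products of sines, and they satisfy
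\[
\sum_i(u_i,|p|u_i)\le\Big(b_0\int\rho^{4/3}+o(1)\Big)K^{4/3},\qquad
N^{-1}\sum_i|u_i|^2\rightharpoonup\rho .
\]

With $\epsilon_p=(p^2+m^2)^{1/2}$ and the Pauli matrices $\boldsymbol\sigma$, the map
\[
U_mu:=\big(2\epsilon_p(\epsilon_p+m)\big)^{-1/2}\big((\epsilon_p+m)u,\ \boldsymbol\sigma\cdot p\,u\big)
\]
is an isometry onto the range of $\Lambda_+$, and it commutes with $|p|$. Consider first the Slater determinant of the $U_0u_i$, with density $\varrho$ and density matrix $\gamma$. The commutator of a function in $C_0^\infty$ with a Riesz transform is compact, so the sum of its matrix elements between $N$ pairs of orthonormal vectors is $o(N)$. Hence $\varrho/N\rightharpoonup\rho$, and $\liminf D(\varrho/N)\ge D(\rho)$.

Place the nuclei independently with distribution $\varrho/N$. As at the end of Section 3, the mean of $\av V$ is at most $0$. By Kato's inequality, the exchange term satisfies
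\[
\tfrac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}\,dx\,dy\le\tfrac\pi4T=O(K^{4/3}).
\]
The mean of $\av W$ is therefore at least $M_*^2K^2(D(\rho)-o(1))$. It follows that for each large $K$ there is a configuration $X$ with $\av{H_0-GW}<0$.

Fix $K$ and this $X$. Take the nuclei at $X/s$ and the orbitals $U_m(s^{3/2}u_i(s\,\cdot))$, which lie in the range of $\Lambda_+$. The energy of this state is at most $s$ times the value of $\av{H_0-GW}$ for $X$ and the orbitals $U_{m/s}u_i$. As $s\to\infty$, these orbitals converge to $U_0u_i$ in $H^{1/2}$. The energy therefore tends to $-\infty$, which completes the proof.

\begin{center}{\bf REFERENCES}\end{center}
\begin{enumerate}
\item J.R.Baxter. Inequalities for potentials of particle systems. {\em Illinois J. Math.} 24, 645--652 (1980).
\item V.I.Burenkov and W.D.Evans. On the evaluation of the norm of an integral operator associated with the stability of one-electron atoms. {\em Proc. Roy. Soc. Edinburgh} A 128, 993--1005 (1998).
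\item S.Chandrasekhar. The maximum mass of ideal white dwarfs. {\em Astrophys. J.} 74, 81--82 (1931).
\item J.G.Conlon, E.H.Lieb and H.-T.Yau. The $N^{7/5}$ law for charged bosons. {\em Commun. Math. Phys.} 116, 417--448 (1988).
\item I.Daubechies. An uncertainty principle for fermions with generalized kinetic energy. {\em Commun. Math. Phys.} 90, 511--520 (1983).
\item W.D.Evans, P.Perry and H.Siedentop. The spectrum of relativistic one-electron atoms according to Bethe and Salpeter. {\em Commun. Math. Phys.} 178, 733--746 (1996).
\item C.Fefferman. The thermodynamic limit for a crystal. {\em Commun. Math. Phys.} 98, 289--311 (1985).
\item G.M.Graf and D.Schenker. On the molecular limit of Coulomb gases. {\em Commun. Math. Phys.} 174, 215--227 (1995).
\item C.Hainzl, M.Lewin and J.P.Solovej. The thermodynamic limit of quantum Coulomb systems. Part II. Applications. {\em Adv. Math.} 221, 488--546 (2009).
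\item G.Hoever and H.Siedentop. Stability of the Brown--Ravenhall operator. {\em Math. Phys. Electron. J.} 5, Paper 6 (1999).
\item M.Lewin, E.H.Lieb and R.Seiringer. The local density approximation in density functional theory. {\em Pure Appl. Anal.} 2, 35--73 (2020).
\item E.H.Lieb and J.L.Lebowitz. The constitution of matter: existence of thermodynamics for systems composed of electrons and nuclei. {\em Adv. Math.} 9, 316--398 (1972).
\item E.H.Lieb, M.Loss and H.Siedentop. Stability of relativistic matter via Thomas--Fermi theory. {\em Helv. Phys. Acta} 69, 974--984 (1996).
\item E.H.Lieb and R.Seiringer. {\em The Stability of Matter in Quantum Mechanics.} Cambridge University Press, 2010.
\item E.H.Lieb and W.E.Thirring. Gravitational collapse in quantum mechanics with relativistic kinetic energy. {\em Ann. Phys.} 155, 494--512 (1984).
\item E.H.Lieb and H.-T.Yau. The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics. {\em Commun. Math. Phys.} 112, 147--174 (1987).
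\item E.H.Lieb and H.-T.Yau. The stability and instability of relativistic matter. {\em Commun. Math. Phys.} 118, 177--213 (1988).
\item E.E.Salpeter. Energy and pressure of a zero-temperature plasma. {\em Astrophys. J.} 134, 669--682 (1961).
\item C.Tix. Strict positivity of a relativistic Hamiltonian due to Brown and Ravenhall. {\em Bull. London Math. Soc.} 30, 283--290 (1998).
\end{enumerate}

\end{document}
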